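\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{quesx}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CP}{\mathcal P}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
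\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\title[Almost elementary crossed product models]{Almost elementary crossed product models for all unital classifiable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every unital classifiable $C^*$-algebra is the reduced crossed product of a free, minimal, amenable, almost elementary action of a countable group on a one-dimensional continuum. A single torsion-free elementary amenable group serves for all stably finite algebras, and one further group serves for all Kirchberg algebras. This removes the restriction on the Elliott invariant from a theorem of Ma and Wu, and it solves the problem of deciding which unital classifiable $C^*$-algebras are crossed products of commutative ones. The bound on the dimension is optimal.
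\end{abstract}
\maketitle

\section{Introduction}

A $C^*$-algebra is called \emph{classifiable} if it is separable, simple, nuclear and $\CZ$-stable and satisfies the UCT. The classification theorem of the Elliott program says that a unital classifiable $C^*$-algebra $A$ is determined up to isomorphism by the invariant
\begin{equation}\label{eq:inv}
\bigl(K_0(A),\,[1_A],\,K_1(A),\,T(A),\,\rho_A\colon K_0(A)\to\Aff T(A)\bigr);
\end{equation}
see \cite{CGSTW,Ph} and the references there. For an algebra built from dynamics, $\CZ$-stability is usually the hardest hypothesis to verify. Two dynamical conditions that lead to it are almost finiteness, due to Matui \cite{Mat} and Kerr \cite{Ke}, and pure infiniteness (see \cite{Ma}). Ma and Wu \cite{MW1} unified them in the notion of an \emph{almost elementary} \'etale groupoid with compact unit space. In \cite{MW2} they asked whether this notion accounts for all of classifiability.

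\begin{quesx}\label{q:ae}
Does every unital classifiable $C^*$-algebra have a minimal, amenable, second countable, almost elementary groupoid model, possibly with a twist?
\end{quesx}

The main theorem of \cite{MW2} gives a positive answer for four classes of invariants. These are the invariants of Kirchberg algebras, of AF algebras, of the orbit-breaking algebras of \cite{DPS2} with finite-dimensional trace simplex and a unique state on $K_0$, and of crossed products by free minimal actions of amenable groups on finite-dimensional spaces. Ma, Wu, Wu and Zhao \cite{MWWZ} recently added monotracial and traceless algebras with the $K$-theory of the $C^*$-algebra of an amenable group.

Without the requirement of almost elementariness, groupoid models are now known in full generality. Li \cite{Li} constructed twisted principal models in the stably finite case. Their unit spaces have dimension at most three, and at most one when the $K$-groups are torsion-free. Ivanov and Raad \cite{IR} removed the twist, and Evington and Sibbel \cite{ES} found untwisted principal models for all UCT Kirchberg algebras. Much less is known if the groupoid has to come from a group action. The next question is posed in \cite{MW2} and is Problem XLV of \cite{STW}.

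\begin{quesx}\label{q:cp}
Which unital classifiable $C^*$-algebras have the form $C(X)\rtimes_r\Gamma$, for an action of a countable group on a compact metrizable space?
\end{quesx}

Ma and Wu showed that a group that produces $\CZ$ must be amenable, torsion-free and rationally acyclic \cite[Theorem 4.5]{MW2}. Curda, Hua and Slutsky \cite{CHS} then used acyclic groups to realize $\CZ$ and $\mathcal O_\infty$, and with them every strongly self-absorbing algebra satisfying the UCT. Buss and Kranz \cite{BK} obtained all unital UCT Kirchberg algebras from partial actions.

We answer both questions, with the same models.

\begin{thmx}\label{thm:main}
There are countable torsion-free acyclic groups $\Gamma_{\mathrm f}$ and $\Gamma_{\mathrm p}$, the first of them elementary amenable, with the following property. Let $A$ be a unital classifiable $C^*$-algebra. Put $\Gamma=\Gamma_{\mathrm f}$ if $A$ is stably finite and $\Gamma=\Gamma_{\mathrm p}$ if $A$ is purely infinite. Then there is a free, minimal, amenable, almost elementary action of $\Gamma$ on a one-dimensional continuum $X$ such that
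\[
A\cong C(X)\rtimes_r\Gamma .
\]
The action is almost finite in the first case and purely infinite in the second.
\end{thmx}

Together with the results of \cite{MW1}, this gives a dynamical characterization of classifiability.

\begin{corx}\label{cor:char}
For an infinite-dimensional unital $C^*$-algebra $A$, the following are equivalent.
\begin{enumerate}
\item $A$ is classifiable.
\item $A$ is the reduced $C^*$-algebra of a minimal, effective, amenable, second countable, almost elementary Hausdorff \'etale groupoid with compact unit space.
\item $A$ is the reduced crossed product of a free, minimal, amenable, almost elementary action of a countable group on a compact metrizable space.
\end{enumerate}
\end{corx}

\begin{corx}\label{cor:diag}
Every unital classifiable $C^*$-algebra has a $C^*$-diagonal with trivial twist whose spectrum is connected and one-dimensional.
\end{corx}

Theorem \ref{thm:main} is sharp in two respects. The dimension cannot be lowered, because $\CZ$ has no nontrivial projections. Two groups are needed, because an amenable action on a compact space has an invariant probability measure exactly when the group is amenable. Our groups are not finitely generated. We do not treat non-unital algebras, for which the unit space cannot be compact.

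The proof is organized around homology groups $H_n(X,\Gamma)$, $n\in\Z$, to which $H_p(\Gamma;H^q(X))$ contributes in degree $p-q$. We begin with an acyclic group acting on an acyclic space and having the required simplex of invariant measures. An extension by an infinite torus then places $K_0(A)$, with its unit and its pairing with traces, in degree $0$. This creates a great deal of unwanted homology, but we can arrange that all of it lies in negative degrees. We remove it by alternating two operations: a blow-up, which lowers the dimension of the space, and an extension by circles, which kills classes in degree $-1$. Neither affects the degrees $n\geq0$. Each is accompanied by an enlargement of the group which keeps the action minimal and does not change the invariant measures. In the limit the space is one-dimensional and homology agrees with $K$-theory.

Several ingredients come from earlier work. Our starting point, Proposition \ref{prop:Z}, is the system built in \cite{CHS} from the point-like spaces of Deeley, Putnam and Strung \cite{DPS1}, and we owe to \cite{CHS} the idea of changing the dynamics by an acyclic group without changing $K$-theory. Wreath products are used for a similar purpose in \cite{MWWZ}. Lemma \ref{lem:skew} is an explicit variant of the minimal skew products of Glasner and Weiss \cite{GW}, and Proposition \ref{prop:simplex} imitates the realization of trace simplices by interval algebras \cite{Th}. The blow-up is in the spirit of the resolutions used in dimension theory \cite{Wa}.

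\section{Preliminaries}

All groups that act are countable and discrete. We write $\T=\R/\Z$ additively, and $H^*(X)$ denotes \v Cech cohomology with integer coefficients. A \emph{continuum} is a nonempty compact connected metrizable space. A compact space is \emph{acyclic} if it has the cohomology of a point, and a group is \emph{acyclic} if it has the integral homology of a point. Acyclicity of spaces is preserved by products and inverse limits. Acyclicity of groups is preserved by direct sums, extensions, free products and directed unions. If an acyclic normal subgroup acts trivially on a module, then dividing it out does not change group homology with coefficients in that module.

We write $\Delta^{(S)}=\bigoplus_S\Delta$ and $\Delta\wr\Gamma=\Delta^{(\Gamma)}\rtimes\Gamma$. The trivial group counts as cyclic. Recall that a torsion-free group with a cyclic subgroup of finite index is cyclic.

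For an action $\Gamma\curvearrowright X$ and an open set $O\subseteq X$, we write $X\prec O$ if there are open sets $U_1,\dots,U_n$ covering $X$ and $\gamma_1,\dots,\gamma_n\in\Gamma$ such that the sets $\gamma_iU_i$ are pairwise disjoint subsets of $O$. An action is almost elementary if its transformation groupoid is. We refer to \cite{MW1} for the definition, since we use it only through the following facts.

\begin{thm}\label{thm:known}\leavevmode
\begin{enumerate}
\item A minimal, effective, amenable, second countable, almost elementary Hausdorff \'etale groupoid with infinite compact unit space has a classifiable reduced $C^*$-algebra \cite{MW1}.
\item A free action of an infinite elementary amenable group on a finite-dimensional compact metrizable space is almost finite \cite{KN}, and hence almost elementary \cite{MW1}.
\item A free minimal action on an infinite compact metrizable space $X$, such that $X\prec O$ for every nonempty open $O$, is purely infinite \cite[Theorem 5.1]{Ma}, and hence almost elementary \cite[Proposition 5.2]{MW2}.
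\end{enumerate}
\end{thm}

\begin{defn}
A \emph{system} $(X,\Gamma)$ is an action of a nontrivial torsion-free group $\Gamma$ on a continuum $X$. It is \emph{good} if the action is free, minimal and amenable, and \emph{acyclic} if both $X$ and $\Gamma$ are acyclic. Its simplex of invariant probability measures is denoted by $M_\Gamma(X)$.

An \emph{extension} of $(X,\Gamma)$ is a system $(X',\Gamma')$ with $\Gamma\leq\Gamma'$, together with a $\Gamma$-equivariant continuous surjection $\pi\colon X'\to X$. It is \emph{regular} if $\Gamma'=N\rtimes\Gamma$, where $N$ is acyclic and elementary amenable, preserves every fibre of $\pi$, and acts on each fibre freely and strictly ergodically (that is, minimally and uniquely ergodically). The \emph{limit} of a sequence of extensions $(X_n,\Gamma_n)$ is $(\varprojlim X_n,\bigcup\Gamma_n)$.
\end{defn}

Suppose that a group acts on $X$ and preserves a probability measure $\mu$ and a function $w\in C(X)$. If $p\colon X\to Z$ is an equivariant map to a uniquely ergodic space with invariant measure $\nu$, then
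\begin{equation}\label{eq:indep}
\int(\varphi\circ p)\,w\,d\mu=\int\varphi\,d\nu\int w\,d\mu\qquad(\varphi\in C(Z)),
\end{equation}
because $p_*(w\mu)$ is invariant. In particular, a direct sum of groups acts strictly ergodically on a product of strictly ergodic spaces. We shall also use that an action of an amenable group is minimal if all its invariant probability measures have full support.

\begin{lem}\label{lem:regular}\leavevmode
\begin{enumerate}
\item Each of freeness, minimality and amenability passes to limits, and the simplex of invariant measures of a limit is $\varprojlim M_{\Gamma_n}(X_n)$.
\item Each of these three properties passes to regular extensions, and for a regular extension $\pi_*\colon M_{\Gamma'}(X')\to M_\Gamma(X)$ is an affine homeomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows directly from the definitions. We prove (ii). If $\Gamma$ acts freely, an element of $\Gamma'\setminus N$ moves every fibre, while $N$ acts freely on each fibre. A closed invariant subset of $X'$ is a union of fibres, which gives minimality. If $\Gamma\curvearrowright X$ is amenable, then so is $\Gamma'\curvearrowright X$ because $N$ is amenable, and hence so is $\Gamma'\curvearrowright X'$. Finally, a probability measure on $X$ has an $N$-invariant lift because $N$ is amenable, and this lift is unique by disintegration. The lift of a $\Gamma$-invariant measure is therefore $\Gamma'$-invariant.
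\end{proof}

We now introduce the homology groups. For a cochain complex $C$ of $\Gamma$-modules, let $H_n(\Gamma;C)$, $n\in\Z$, be the homology of the direct sum total complex of $B_*\otimes_\Gamma C$. Here $B_*$ is the bar resolution and $C^q$ is placed in homological degree $-q$. These groups are invariant under quasi-isomorphism, have long exact sequences and commute with directed colimits. If $E[-j]$ denotes a module $E$ placed in cohomological degree $j$, then $H_n(\Gamma;E[-j])=H_{n+j}(\Gamma;E)$.

\begin{defn}
For a system $(X,\Gamma)$, let $\CC(X)$ be the complex of global sections of the Godement resolution of the constant sheaf $\Z$, and put
\[
H_n(X,\Gamma)=H_n(\Gamma;\CC(X)).
\]
The image of $1\in H^0(X)$ in $H_0(X,\Gamma)$ is denoted by $[1]$.
\end{defn}

This is a form of the groupoid homology of \cite{CM}; see also \cite{DW}. An extension induces maps $H_n(X,\Gamma)\to H_n(X',\Gamma')$. By continuity of \v Cech cohomology, the homology of a limit is the colimit of the homology groups of the terms.

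Let $\CD(X)$ be the complex $C(X,\R)\to C(X,\T)$, in cohomological degrees $0$ and $1$. The exact sequence $0\to\Z\to\R\to\T\to0$ gives a natural quasi-isomorphism between $\CD(X)$ and the truncation $\tau_{\leq1}\CC(X)$. Suppose that $t\in\Gamma\setminus\{1\}$, $u\in C(X,\T)$ and $\varphi\in C(X,\R)$ satisfy $tu-u=\varphi$ mod $\Z$. Then $(\varphi,u)$ is a cycle of degree zero in the cone of $t-1$ on $\CD(X)$, and this cone computes $H_*(\langle t\rangle;\CD(X))$. We denote the resulting class by
\[
[t,u,\varphi]\in H_0(X,\Gamma).
\]

\begin{defn}
A complex $C$ of $\Gamma$-modules is \emph{negligible} if $H_n(\Gamma;C)=0$ for all $n\geq0$ and $H_{-1}(\Gamma;C)$ is free abelian.
\end{defn}

Well-ordered filtrations are always understood to start at $0$, to be exhaustive, and to be continuous at limit ordinals.

\begin{lem}\label{lem:negl}\leavevmode
\begin{enumerate}
\item A complex that has a well-ordered filtration with negligible subquotients is negligible.
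\item Let $P\leq\Gamma$ be trivial or infinite cyclic, let $E$ be a $P$-module, and let $j\geq2$. If $P$ is trivial or $E$ is free abelian, then $(\Ind_P^\Gamma E)[-j]$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By transfinite induction, the homology of each stage vanishes in degrees $n\geq0$. At a successor stage the map on $H_{-1}$ is injective and its cokernel embeds in a free abelian group, so the cokernel is free. Thus $H_{-1}$ has a well-ordered filtration with free subquotients, and is free.

(ii) The homology in degree $n$ is $H_{n+j}(P;E)$. This vanishes if $n+j\geq2$. For $n+j=1$ it is zero if $P$ is trivial, and is the subgroup $E^P$ of $E$ otherwise.
\end{proof}

\section{Acyclic dynamical systems}

In this section we construct the systems from which the models are assembled. The first one is due to Curda, Hua and Slutsky \cite{CHS}. We include a short proof.

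\begin{prop}\label{prop:Z}
There is a free, strictly ergodic, acyclic system $(Z_0,\Delta_0)$ with $\Delta_0$ elementary amenable.
\end{prop}

\begin{proof}
Applying the main construction of \cite{DPS1} to a strictly ergodic diffeomorphism of an odd sphere \cite{FH} gives a strictly ergodic homeomorphism of an infinite acyclic continuum $Z_*$.

Let $(Y,\Omega)$ be a free, strictly ergodic system with $Y$ acyclic and $\Omega$ elementary amenable. Let $B$ be the group of sequences $\Z\to\Omega$ that are trivial near $-\infty$ and constant near $+\infty$, and let $\Omega^+=B\rtimes\Z$, with $\Z$ acting by shifts. As $B$ is an increasing union of finite powers of $\Omega$, the group $\Omega^+$ is torsion-free and elementary amenable. It acts on $Y^\Z\times Z_*$, with $B$ acting coordinatewise on $Y^\Z$, and $\Z$ acting by the shift on $Y^\Z$ and by the given homeomorphism on $Z_*$. This action is free. By \eqref{eq:indep} its only invariant probability measure is the product measure, so it is strictly ergodic. It is an extension of $(Y,\Omega)$ through the coordinate $0$.

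Start with $(Z_*,\Z)$, iterate, and let $(Z_0,\Delta_0)$ be the limit. For $h\in\Omega$ let $\phi(h)\in B$ be equal to $h$ at positive integers and trivial elsewhere. Then $\phi$ is a homomorphism, and $h=s\phi(h)s^{-1}\phi(h)^{-1}$ for a generator $s$ of $\Z$. Hence $\Delta_0$ is binate, and binate groups are acyclic \cite{Be}.
\end{proof}

The invariant measure $\nu_0$ on $Z_0$ has no atoms. By a Baire category argument, some continuous real function on $Z_0$ has an atomless distribution. Composing it with its distribution function, we obtain a continuous map $f\colon Z_0\to[0,1]$ that carries $\nu_0$ to Lebesgue measure. For the rest of the paper we fix the free, strictly ergodic, acyclic system
\[
(Z,\Delta)=(Z_0^{\N},\Delta_0^{(\N)}),\qquad\N=\{1,2,\dots\},
\]
and an element $a_0\in\Delta\setminus\{1\}$. For $\zeta\in Z$ and $\lambda\in\Delta$, put
\begin{align*}
h_s(\zeta)&=\sum_{n\geq1}\max(0,1-2ns)\,f(\zeta_n)&&(s>0),\\
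c_s(\lambda,\zeta)&=\sum_{n\geq1}\max(0,1-2ns)\bigl(f(\lambda_n\zeta_n)-f(\zeta_n)\bigr)&&(s\geq0).
\end{align*}
Each $c_s$ is a cocycle, and for fixed $\lambda$ it is jointly continuous in $(s,\zeta)\in[0,\infty)\times Z$. For $s>0$ we have $c_s(\lambda,\zeta)=h_s(\lambda\zeta)-h_s(\zeta)$, and $h_s=0$ for $s\geq1/2$. The cocycle $c_0$, on the other hand, is far from being a coboundary.

\begin{lem}\label{lem:skew}
Let $K$ be a compact metrizable abelian group and $\phi\colon\R\to K$ a continuous homomorphism with dense range. Then the action $\lambda(\zeta,k)=(\lambda\zeta,\,k+\phi(c_0(\lambda,\zeta)))$ of $\Delta$ on $Z\times K$ is strictly ergodic. Its invariant measure is the product of $\nu_0^\N$ and Haar measure.
\end{lem}

\begin{proof}
Let $\mu$ be an invariant probability measure and $m$ a nontrivial complex character of $K$. Then $m(\phi(r))=e^{i\alpha r}$ for some real $\alpha\neq0$. Let $\varphi\in C(Z_0^n)$ and $l\geq n$. The function $m(k)\exp(-i\alpha\sum_{j\leq l}f(\zeta_j))$ is $\Delta_0^l$-invariant, so \eqref{eq:indep} gives
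\[
\Bigl|\int\varphi(\zeta_1,\dots,\zeta_n)\,m(k)\,d\mu\Bigr|\leq\|\varphi\|\,\Bigl|\int_0^1e^{i\alpha r}\,dr\Bigr|^{\,l-n}.
\]
The right side tends to $0$ as $l\to\infty$. Thus $\mu$ is the product measure, which has full support.
\end{proof}

The next system will provide the traces in the stably finite case.

\begin{prop}\label{prop:simplex}
For every nonempty metrizable Choquet simplex $T$ there is a good acyclic system $(Y,\Delta)$ with $M_\Delta(Y)\cong T$.
\end{prop}

\begin{proof}
By \cite{Bl}, $T$ is the trace simplex of a simple unital AF algebra. Telescoping its Bratteli diagram, we write $T$ as an inverse limit of finite-dimensional simplices $\Sigma_n$, $n\geq0$, along affine maps $\psi_n\colon\Sigma_n\to\Sigma_{n-1}$ with range in the relative interior.

Choose paths $\beta_n\colon[0,1]\to\Sigma_n$ passing through all vertices, and let $\bar\beta_n\colon\Prob[0,1]\to\Sigma_n$ be given by $\bar\beta_n(m)=\int\beta_n\,dm$. The image under $\bar\beta_n$ of the measures with strictly positive continuous density is convex and dense, so it contains the relative interior. By choosing values at the vertices, we obtain affine maps $\eta_n$ from $\Sigma_n$ to such measures with $\bar\beta_{n-1}\eta_n=\psi_n$. Let $q_n(y,\cdot)\colon[0,1]\to[0,1]$ be the inverse of the distribution function of $\eta_n(\beta_n(y))$. Then $q_n$ is jointly continuous.

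Let $\Delta_0^n$ act on the second factor of $Y_n=[0,1]\times Z_0^n$, and define $Y_n\to Y_{n-1}$ by
\[
(y,\zeta_1,\dots,\zeta_n)\longmapsto\bigl(q_n(y,f(\zeta_n)),\zeta_1,\dots,\zeta_{n-1}\bigr).
\]
The limit $(Y,\Delta)$ is free and acyclic. The invariant measures on $Y_n$ are the measures $m\times\nu_0^n$, and the bonding map sends $m$ to $\eta_n\bar\beta_n(m)$. Hence the maps $\bar\beta_n$ and $\eta_n$ intertwine this inverse system with $(\Sigma_n,\psi_n)$, and $M_\Delta(Y)\cong T$. Since $\eta_n$ takes values in measures of full support, every invariant measure on $Y$ has full support. So the action is minimal.
\end{proof}

For purely infinite algebras we use the following system instead.

\begin{prop}\label{prop:paradox}
There is a good acyclic system $(Y,\Omega)$ with the following properties.
\begin{enumerate}
\item For every $k$ there are pairwise disjoint open sets $U_1,\dots,U_k$ with $Y\prec U_i$ for all $i$.
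\item There are nontrivial $a,g\in\Omega$ that preserve no common probability measure on $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Omega_0=\Delta*\Delta$ act on its Bass--Serre tree, whose edges are the elements of $\Omega_0$ and whose vertices are the cosets $v$ of the two free factors. Fix $z_0\in Z$. To a vertex $v$ attach the copy $Z_v=v\times_\Delta Z$ of $Z$. Each edge $h\in v$ marks the point $[h,z_0]\in Z_v$. The marked points of $Z_v$ are distinct and dense. For a finite subtree $F$, glue the spaces $Z_v$, $v\in F$, by identifying the two marked points of each edge of $F$. The result $Y_F$ is an acyclic continuum. Let $Y_0=\varprojlim Y_F$, taken along the maps that collapse each additional branch to its point of attachment. Then $(Y_0,\Omega_0)$ is an acyclic system.

For an oriented edge $e$, let $U_e\subseteq Y_0$ be the open set of points lying strictly beyond the gluing point of $e$. Every nonempty open subset of $Y_F$ contains the marked point of an edge outside $F$. So every nonempty open subset of $Y_0$ contains some $U_e$. Moreover, every half-tree properly contains a translate of every half-tree. Therefore, for each oriented edge $e$ and each nonempty open $O\subseteq Y_0$,
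\begin{equation}\label{eq:prox}
h(Y_0\setminus U_e)\subseteq O\quad\text{for some }h\in\Omega_0.
\end{equation}
The two orientations of an edge give disjoint sets $U_e$, whose complements cover $Y_0$. Thus \eqref{eq:prox} shows that the action is minimal and that $Y_0\prec O$ for every nonempty open $O$. This gives (i) for $Y_0$. For (ii), take four pairwise disjoint sets $U_{e_1},\dots,U_{e_4}$, and choose $a$ and $g$ with $a(Y_0\setminus U_{e_1})\subseteq U_{e_2}$ and $g(Y_0\setminus U_{e_3})\subseteq U_{e_4}$. A common invariant probability measure would give full measure to both $U_{e_1}\cup U_{e_2}$ and $U_{e_3}\cup U_{e_4}$.

Each point of $Y_0$ is a gluing point, or lies in exactly one $Z_v$, or determines an end of the tree. This defines an equivariant Borel map from $Y_0$ to the vertices and ends of the barycentric subdivision. All vertex stabilizers are amenable, so the action on $Y_0$ is amenable by \cite[Proposition 5.2.1 and Lemma 5.2.6]{BO}.

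It remains to make the action free. Let $(g_j)$ list every nontrivial element of $\Omega_0$ infinitely often. Let $Z_j$ be the space of maps $\xi\colon\Omega_0\to Z$ with $\xi(hg_j)=a_0^{-1}\xi(h)$. Let $\Delta_j$ be the group of maps $\psi\colon\Omega_0\to\Delta$ with $\psi(hg_j)=a_0^{-1}\psi(h)a_0$ that are supported on finitely many cosets of $\langle g_j\rangle$. Then $Z_j$ is a product of copies of $Z$, the group $\Delta_j$ is the corresponding direct sum of copies of $\Delta$, and $\Omega_0$ acts on both by left translation. Put
\[
Y=Y_0\times\prod_jZ_j,\qquad\Omega=\Bigl(\bigoplus_j\Delta_j\Bigr)\rtimes\Omega_0 .
\]
This is an acyclic regular extension of $(Y_0,\Omega_0)$, so it is minimal and amenable, and it inherits (i) and (ii). The normal subgroup acts freely. An element $\psi h$ with $h\in\Omega_0\setminus\{1\}$ acts as $g_j$ on some factor $Z_j$, namely on any factor with $g_j=h$ and $\psi_j=1$. It has no fixed point there, since $(g_j\xi)(1)=a_0\xi(1)\neq\xi(1)$.
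\end{proof}

\section{Torus extensions and blow-ups}

We describe two ways of extending a system $(X,\Gamma)$. In both, the new group is $\Gamma'=\Delta\wr\Gamma$, and we write $N=\Delta^{(\Gamma)}$.

\begin{con}[Torus extension]\label{con:torus}
Let
\[
0\to C(X,\T)\to\widetilde M\to M\to0
\]
be an exact sequence of $\Gamma$-modules in which $M$ is countable and free as an abelian group. Put $K=\Hom(M,\T)$. Let $\widetilde X$ be the space of pairs $(x,\xi)$, where $x\in X$ and $\xi\in\Hom(\widetilde M,\T)$ extends evaluation at $x$. A splitting of abelian groups identifies $\widetilde X$ with $X\times K$. The groups $\Gamma$ and $K$ act on $\widetilde X$, with $\gamma(k\cdot y)=(\gamma k)\cdot\gamma y$, and $\widetilde M$ is a $\Gamma$-submodule of $C(\widetilde X,\T)$.

An embedding $M\to\R$ dualizes to a homomorphism $\phi\colon\R\to K$ with dense range. Let $X'=\widetilde X\times Z^\Gamma$. The group $\Gamma$ acts diagonally, by the left shift on $Z^\Gamma$, and $\lambda\in N$ acts by
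\[
\lambda(y,\zeta)=\Bigl(\Bigl(\sum_{\gamma\in\Gamma}\gamma\,\phi\bigl(c_0(\lambda_\gamma,\zeta_\gamma)\bigr)\Bigr)\cdot y,\ (\lambda_\gamma\zeta_\gamma)_\gamma\Bigr).
\]
The sum is finite, and these formulas define an action of $\Gamma'$. The fibres of $\pi\colon X'\to X$ are copies of $K\times Z^\Gamma$. Apply Lemma \ref{lem:skew} to the copy of $\Delta$ at $1\in\Gamma$, and then \eqref{eq:indep}. This shows that the product measure is the only $N$-invariant probability measure on a fibre. So the extension is regular.
\end{con}

\begin{con}[Blow-up]\label{con:blow}
Let $z\colon X\to\C$ be continuous, put $B=z^{-1}(0)$, and let $\arg\colon\C\setminus\{0\}\to\T$ be the normalized argument. The set
\[
W=\bigl\{(x,\zeta,v)\in X\times Z\times\T:\ x\in B\ \text{ or }\ v=\arg z(x)+h_{|z(x)|}(\zeta)\bigr\}
\]
is closed. It is invariant under the continuous action of $\Delta$ given by
\[
\lambda(x,\zeta,v)=\bigl(x,\ \lambda\zeta,\ v+c_{|z(x)|}(\lambda,\zeta)\bigr).
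\]
The fibre of $W$ over $x\notin B$ is conjugate to $Z$. The fibre over $x\in B$ is $Z\times\T$, with the action of Lemma \ref{lem:skew}. So $\Delta$ acts freely and strictly ergodically on \emph{every} fibre. Put
\[
X'=\bigl\{(x,(\zeta_\gamma,v_\gamma)_{\gamma\in\Gamma})\in X\times(Z\times\T)^\Gamma:\ (\gamma^{-1}x,\zeta_\gamma,v_\gamma)\in W\text{ for all }\gamma\bigr\}.
\]
The group $\Gamma$ acts on $X$ and shifts the coordinates, and $N$ acts coordinatewise through its action on $W$. The fibres of $\pi\colon X'\to X$ are connected, so $X'$ is a continuum, and the extension is regular. Note that the coordinate function $v_1\colon X'\to\T$ satisfies
\begin{equation}\label{eq:v}
v_1=\arg(z\circ\pi)\quad\text{wherever }|z\circ\pi|\geq1/2.
\end{equation}
\end{con}

In both constructions, each fibre is a product of a torus and an acyclic space, and $N$ acts trivially on its cohomology. By proper base change, $\pi_*\Z=\Z$, and $N$ acts trivially on the sheaves $R^k\pi_*\Z$. Put
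\[
E^{q,k}=H^q(X;R^k\pi_*\Z).
\]
For a torus extension, $R^k\pi_*\Z$ is the constant sheaf $\ext kM$. So, as $\Gamma$-modules,
\begin{equation}\label{eq:Etorus}
E^{q,k}=H^q(X)\otimes\ext kM .
\end{equation}
For a blow-up, the cohomology of the fibre over $x$ is the exterior algebra on the classes $[v_\gamma]$ with $x\in\gamma B$, and the other classes $[v_\gamma]$ vanish on this fibre. Hence, for $k\geq1$, products of these classes identify $R^k\pi_*\Z$ with the direct sum of the constant sheaves on the closed sets $\bigcap_{\gamma\in F}\gamma B$, where $F$ runs over the $k$-element subsets of $\Gamma$. This gives
\begin{equation}\label{eq:Eblow}
E^{q,k}=\bigoplus_{|F|=k}H^q\Bigl(\bigcap_{\gamma\in F}\gamma B\Bigr)\qquad(k\geq1).
\end{equation}
Since $\Gamma$ is torsion-free, it acts freely on its nonempty finite subsets. So the module \eqref{eq:Eblow} is induced from the trivial subgroup.

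\begin{lem}\label{lem:leray}
For a torus extension or a blow-up, let $Q$ be the cone of $\CC(X)\to\CC(X')$, and put $L=E^{0,1}$.
\begin{enumerate}
\item The map $H_n(X',\Gamma)\to H_n(X',\Gamma')$ is bijective for all $n$. So there is an exact sequence
\[
\cdots\to H_{n+1}(\Gamma;Q)\to H_n(X,\Gamma)\to H_n(X',\Gamma')\to H_n(\Gamma;Q)\to\cdots.
\]
\item We have $\tau_{\leq1}Q\simeq L[-1]$, and there is an exact sequence $0\to H^1(X)\to H^1(X')\to L$.
\item Suppose that $E^{q,k}[-q-k]$ is negligible whenever $k\geq1$ and $q+k\geq2$. Then $\tau_{\geq2}Q$ is negligible. Consequently $H_{n+1}(\Gamma;L)\to H_n(\Gamma;Q)$ is bijective for $n\geq0$, and is injective with free cokernel for $n=-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Compute $\CC(X')$ as the derived global sections of $R\pi_*\Z$, using Godement resolutions so that everything is $\Gamma'$-equivariant. Filter it by the truncations $\tau_{\leq k}R\pi_*\Z$, and refine this filtration by the truncations of each subquotient. Up to quasi-isomorphism, we obtain a well-ordered filtration with subquotients $E^{q,k}[-q-k]$, ordered first by $k$ and then by $q$.

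The acyclic group $N$ acts trivially on each $E^{q,k}$, so $\Gamma$ and $\Gamma'$ have the same homology with these coefficients. Part (i) follows by induction along the filtration. The terms with $k=0$ make up $\CC(X)$, so $Q$ is filtered by the terms with $k\geq1$. The first of these is $L[-1]$, and all the others lie in degrees at least $2$. This proves (ii). Part (iii) follows from Lemma \ref{lem:negl}(i) and the long exact sequence of $L[-1]\to Q\to\tau_{\geq2}Q$.
\end{proof}

We can now lower the dimension of any system without disturbing its homology in nonnegative degrees.

\begin{prop}\label{prop:flat}
Every system $(X,\Gamma)$ admits a sequence of blow-ups whose limit $(X',\Gamma')$ has the following properties.
\begin{enumerate}
\item $\dim X'\leq1$.
\item $H_n(X,\Gamma)\to H_n(X',\Gamma')$ is bijective for $n\geq0$.
\item The maps $H_{-1}(X,\Gamma)\to H_{-1}(X',\Gamma')$ and $H^1(X)\to H^1(X')$ are injective with free cokernel.
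\end{enumerate}
The group $\Gamma'$ depends only on $\Gamma$.
\end{prop}

\begin{proof}
Consider first a single blow-up. By \eqref{eq:Eblow} and Lemma \ref{lem:negl}(ii), Lemma \ref{lem:leray}(iii) applies. The group $H^0(B)=C(B,\Z)$ is free abelian, since $B$ is compact and metrizable. So $L$ is a free $\Z\Gamma$-module, and $Q$ is negligible. Lemma \ref{lem:leray} now gives (ii) and (iii) for one blow-up, and these properties pass to the limit of any sequence of blow-ups.

We construct the sequence $(X_n,\Gamma_n)$ recursively. When $X_n$ has been constructed, we fix a countable dense subset of $C(X_n,\C)$. By a diagonal enumeration, we arrange that each of these functions, pulled back to some later stage, is used there as the function $z$ of a blow-up. The functions used are then dense in $C(X',\C)$.

Let $C\subseteq X'$ be closed and let $u\colon C\to\T$ be continuous. By Tietze's theorem, one of the functions $z$ that we used satisfies $|z-e^{2\pi iu}|<1/2$ on $C$. Then $u$ is homotopic to $\arg z|_C$, and $\arg z|_C$ extends to $X'$ by \eqref{eq:v}. By Borsuk's homotopy extension theorem, $u$ extends to $X'$. This extension property is equivalent to $\dim X'\leq1$ \cite[Chapter VI]{HW}.

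Finally, $\Gamma'$ is the union of the groups $\Gamma\leq\Delta\wr\Gamma\leq\Delta\wr(\Delta\wr\Gamma)\leq\cdots$.
\end{proof}

The price of Proposition \ref{prop:flat} is new homology in degree $-1$. The next result removes it.

\begin{prop}\label{prop:kill}
Let $(X,\Gamma)$ be a system with $\dim X\leq1$ and $H^1(X)$ free abelian, and let $J\leq H_{-1}(X,\Gamma)$ be a free abelian subgroup. Then there is a torus extension $(X',\Gamma')$ with the following properties.
\begin{enumerate}
\item $H^1(X')$ is free abelian.
\item $H_n(X,\Gamma)\to H_n(X',\Gamma')$ is bijective for $n\geq0$.
\item $H_{-1}(X,\Gamma)\to H_{-1}(X',\Gamma')$ has kernel $J$ and free cokernel.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\dim X\leq1$, we have $H_{-1}(X,\Gamma)=H_0(\Gamma;H^1(X))$, and this group is countable. Represent a basis of $J$ by functions $u_i\in C(X,\T)$, $i\in I$, and fix $t\in\Gamma\setminus\{1\}$. Let $\widetilde M$ be the module obtained from $C(X,\T)$ by adjoining generators $v_i$, subject to the relations $(t-1)v_i=u_i$. Right multiplication by $t-1$ is injective on $\Z\Gamma$. So $C(X,\T)$ embeds in $\widetilde M$, with quotient $M=\bigoplus_I\Z[\Gamma/\langle t\rangle]$. Form the corresponding torus extension. Then $H^1(X')\cong H^1(X)\oplus M$ as abelian groups, which proves (i).

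The stabilizer of a nonempty finite subset of $I\times\Gamma/\langle t\rangle$ is virtually cyclic, and hence cyclic. By \eqref{eq:Etorus}, each $E^{q,k}$ with $k\geq1$ is a direct sum of modules induced from cyclic subgroups, where the inducing modules are $H^q(X)$ up to a sign character. They are free abelian. So Lemma \ref{lem:leray}(iii) applies, with $L=M$. We find that $H_n(\Gamma;Q)=0$ for $n\geq1$, that $H_0(\Gamma;Q)=H_1(\Gamma;M)=\Z^{(I)}$, and that $H_{-1}(\Gamma;Q)$ is free abelian.

The map $H_0(\Gamma;Q)\to H_{-1}(X,\Gamma)$ is, up to sign, the connecting map of the sequence $0\to H^1(X)\to H^1(X')\to M\to0$. It sends the $i$-th generator to the class of $\pm(t-1)v_i=\pm u_i$. It is therefore injective with image $J$. Parts (ii) and (iii) follow from Lemma \ref{lem:leray}(i).
\end{proof}

\section{Systems with prescribed homology}\label{sec:homology}

Throughout this section, $A$ is a unital classifiable $C^*$-algebra and $G_j=K_j(A)$. We speak of the \emph{finite case} if $T(A)\neq\emptyset$, and of the \emph{infinite case} otherwise. In the finite case, let $(Y,\Omega)$ be the system of Proposition \ref{prop:simplex} for $T=T(A)$, so that $\Omega=\Delta$, and put $a=a_0$ and $g=1$. In the infinite case, let $(Y,\Omega)$, $a$ and $g$ be as in Proposition \ref{prop:paradox}.

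The group $\Theta_1=\Delta\wr\Delta$ acts on $Z\times Z^\Delta$, and $\Theta_2=\Delta\wr\Omega$ acts on $Y\times Z^\Omega$. Put
\[
X_0=(Z\times Z^\Delta)\times(Y\times Z^\Omega),\qquad\Gamma_0=\Theta_1\times\Theta_2 .
\]
This is a regular extension of $(Y,\Omega)$. So $(X_0,\Gamma_0)$ is a good acyclic system, and we may identify $M_{\Gamma_0}(X_0)$ with $T(A)$. We write $\tau_\mu$ for the trace on $A$ corresponding to $\mu$.

Torsion in $K_0(A)/\Z[1_A]$ will be produced by modules induced from subgroups isomorphic to $\Z^2$. Their exterior powers could contribute unwanted homology in degree $0$. We prevent this by using cyclic subgroups of $\Theta_1$ and $\Theta_2$ in general position. For $k\geq1$, let $\delta_k\in\Delta^{(\Omega)}$ take the value $a_0^k$ at $1$ and be trivial elsewhere, and put $b_k=\delta_ka\in\Theta_2$. Define $b_k\in\Theta_1$ in the same way, with $(\Delta,a_0)$ in place of $(\Omega,a)$.

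\begin{lem}\label{lem:maln}
Let $\Theta$ be $\Theta_1$ or $\Theta_2$. Any two distinct points of $\bigsqcup_{k\geq1}\Theta/\langle b_k\rangle$ have trivial common stabilizer.
\end{lem}

\begin{proof}
We use the notation for $\Theta_2$. Consider an element $\psi s$ with $\psi\in\Delta^{(\Omega)}$ and $s\in\Omega\setminus\{1\}$. For a coset $O=\langle s\rangle h$, form the finite product
\[
\Pi_O=\cdots\psi(sh)\,\psi(h)\,\psi(s^{-1}h)\cdots.
\]
Conjugation by $\psi'\in\Delta^{(\Omega)}$ replaces $\psi(h)$ by $\psi'(h)\psi(h)\psi'(s^{-1}h)^{-1}$, and so does not change $\Pi_O$. Conjugation by an element of $\Omega$ translates the cosets. For $b_k^n$ with $n\neq0$, we have $\Pi_O=a_0^{k\operatorname{sgn}n}$ if $O\subseteq\langle a\rangle$, and $\Pi_O=1$ otherwise.

Suppose that $xb_j^mx^{-1}=b_k^n$ with $m,n\neq0$ and $x=\psi h$. We must show that $j=k$ and $x\in\langle b_k\rangle$. Comparing the products gives $h\langle a\rangle=\langle a\rangle$. Hence $h\in\langle a\rangle$, $m=n$ and $j=k$. After multiplying $x$ by a power of $b_k$, we may assume that $h=1$. Then $\psi$ commutes with $b_k^n$, so its finite support is invariant under $a^n$. Thus $\psi=1$.
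\end{proof}

We say that a module has a \emph{triangular basis} $(m_s)_{s\in S}$ if this is a $\Z$-basis indexed by a set $S$ on which the group acts, the orbits in $S$ are well-ordered, and $\gamma m_s-m_{\gamma s}$ always lies in the span of the basis vectors from earlier orbits.

\begin{con}\label{con:module}
Let $\Theta$ be $\Theta_1$ or $\Theta_2$, let $g\in\Theta$, and let $\partial\colon R\to F$ be a homomorphism of countable free abelian groups with chosen bases. Let $r$ run over the basis of $R$ and $\sigma$ over the finite binary words, including the empty word $\varnothing$. Choose pairwise distinct elements $b_{r,\sigma}$ among the $b_k$. Let $P_1$ be the free $\Z\Theta$-module on symbols $p_{r,\sigma}$. Let $P_0$ be the free $\Z\Theta$-module on the basis of $F$ and on symbols $w_{r,\sigma}$, $\sigma\neq\varnothing$. Write $w_{r,\varnothing}=\partial r$, and define $d\colon P_1\to P_0$ by
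\begin{equation}\label{eq:d}
dp_{r,\sigma}=w_{r,\sigma}-(g-1)w_{r,\sigma0}-(b_{r,\sigma}-1)w_{r,\sigma1}.
\end{equation}
Let $V$ be the cokernel of $d$.

Filter this complex as follows. First adjoin the basis of $F$. Then go through the pairs $(r,\sigma)$ in order of the length of $\sigma$, adjoining first $w_{r,\sigma0}$, and then $w_{r,\sigma1}$ together with $p_{r,\sigma}$. Each subquotient is a free resolution of $\Z\Theta$ or of $\Z[\Theta/\langle b_{r,\sigma}\rangle]$. Hence $d$ is injective and $V$ has a triangular basis. By Lemma \ref{lem:maln}, points of its index set have cyclic stabilizers, and two distinct points have trivial common stabilizer.

On passing to coinvariants, \eqref{eq:d} becomes $dp_{r,\sigma}=w_{r,\sigma}$. So $\Z\otimes_\Theta P$ is the direct sum of $\partial\colon R\to F$, with $r$ corresponding to $p_{r,\varnothing}$, and a contractible complex.
\end{con}

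Choose a countable free abelian group $F$ and an exact sequence
\begin{equation}\label{eq:pres}
0\to R\xrightarrow{(\epsilon,\partial)}\Z\oplus F\to G_0\to0
\end{equation}
in which $(1,0)$ maps to $[1_A]$. We use the same letter for $e\in F$ and for the image of $(0,e)$ in $G_0$.

Apply Construction \ref{con:module} to $\Theta_2$, our element $g$, and $\partial\colon R\to F$. Call the result $P^2$ and $V_2$. Apply it also to $\Theta_1$, the element $1$, and the map $\Z\to0$, and call the result $P^1$ and $V_1$. In $P^1$, the relation for the empty word has the form
\begin{equation}\label{eq:root}
dp=(t-1)w,
\end{equation}
where $p\in P^1_1$ and $-w\in P^1_0$ are basis elements and $t\in\Theta_1\setminus\{1\}$. Let $M'$ be a free $\Z\Gamma_0$-module of countably infinite rank, and put
\[
M=(V_1\otimes V_2)\oplus M'.
\]

\begin{lem}\label{lem:wedge}
The complex $(\ext kM)[-k]$ is negligible for every $k\geq2$.
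\end{lem}

\begin{proof}
Let $S_1$ and $S_2$ index the triangular bases of $V_1$ and $V_2$. With the lexicographic order, $M$ has a triangular basis indexed by $S=(S_1\times S_2)\sqcup S'$, where $\Gamma_0$ acts freely on $S'$. Two distinct points of $S_1\times S_2$ differ in at least one coordinate. Their common stabilizer is therefore trivial in one factor of $\Theta_1\times\Theta_2$ and cyclic in the other. So every finite subset of $S$ with at least two elements has a virtually cyclic, and hence cyclic, stabilizer.

To a $k$-element subset of $S$, attach the list of the orbits of its elements in decreasing order. These lists are well-ordered lexicographically. They define a well-ordered filtration of $\ext kM$ whose subquotients are direct sums of modules $\Ind_P^{\Gamma_0}\Z$, where $P$ is the stabilizer of a $k$-element subset and acts by a sign character. Lemma \ref{lem:negl} completes the proof.
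\end{proof}

The unit and the traces are encoded in the following map.

\begin{lem}\label{lem:chi}
There is a homomorphism of $\Theta_2$-modules $\chi\colon P^2_0\to C(X_0,\R)$ such that
\begin{equation}\label{eq:chi}
\chi(dp_{r,\varnothing})=-\epsilon(r),\qquad\chi(dp_{r,\sigma})=0\quad(\sigma\neq\varnothing).
\end{equation}
In the finite case, it can be chosen so that $\int\chi(e)\,d\mu=\tau_\mu(e)$ for all $e\in F$ and $\mu\in M_{\Gamma_0}(X_0)$.
\end{lem}

\begin{proof}
In the finite case, integration maps $C(X_0,\R)$ onto $\Aff M_{\Gamma_0}(X_0)$. Choose a linear right inverse that sends $1$ to $1$, and compose it with $\rho_A$. This gives a homomorphism $x\mapsto\varphi_x$ from $G_0$ to $C(X_0,\R)$ with $\varphi_{[1_A]}=1$. Put $\chi(e)=\varphi_e$ for $e\in F$, and $\chi(w_{r,\sigma})=0$ for $\sigma\neq\varnothing$. Then \eqref{eq:chi} follows from \eqref{eq:pres}.

In the infinite case, each $b=b_k\in\Theta_2$ acts on $Y$ as $a$ does. So $g$ and $b$ preserve no common probability measure on $X_0$. We claim that
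\[
(g-1)C(X_0,\R)+(b-1)C(X_0,\R)=C(X_0,\R).
\]
Otherwise the adjoint of $(\varphi,\varphi')\mapsto(g-1)\varphi+(b-1)\varphi'$ is not bounded below. Then there are signed measures $\mu_n$ of norm one with $\|g\mu_n-\mu_n\|+\|b\mu_n-\mu_n\|\to0$. A weak$^*$ limit point of the measures $|\mu_n|$ is invariant under $g$ and $b$, which is impossible. Now put $\chi=0$ on $F$. By \eqref{eq:d} and the claim, we can choose $\chi(w_{r,\sigma0})$ and $\chi(w_{r,\sigma1})$ by induction on the length of $\sigma$ so that \eqref{eq:chi} holds.
\end{proof}

\begin{prop}\label{prop:first}
There is a torus extension $(X_1,\Gamma_1)$ of $(X_0,\Gamma_0)$ with the following properties.
\begin{enumerate}
\item $H^1(X_1)$ is free abelian, $H_n(X_1,\Gamma_1)=0$ for $n\geq1$, and $H_{-1}(X_1,\Gamma_1)$ is free abelian of infinite rank.
\item There is an isomorphism $\iota\colon G_0\to H_0(X_1,\Gamma_1)$ with $\iota[1_A]=[1]$.
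\item For each $e\in F$ there is $u_e\in C(X_1,\T)$ with $\iota(e)=[t,u_e,\chi(e)]$.
\end{enumerate}
\end{prop}

\begin{proof}
The module $M$ has the free resolution $L_2\to L_1\to L_0$, where
\[
L_2=P^1_1\otimes P^2_1,\qquad L_1=(P^1_1\otimes P^2_0)\oplus(P^1_0\otimes P^2_1),\qquad L_0=(P^1_0\otimes P^2_0)\oplus M'.
\]
Define a $\Gamma_0$-homomorphism $\theta\colon L_1\to C(X_0,\R)$ by $\theta(p\otimes y)=\chi(y)$ for $y\in P^2_0$, with $p$ as in \eqref{eq:root}, and by $\theta=0$ on all other basis elements. By \eqref{eq:chi},
\begin{equation}\label{eq:theta}
\theta\bigl(d(p\otimes p_{r,\varnothing})\bigr)=-\chi(dp_{r,\varnothing})=\epsilon(r),
\end{equation}
and $\theta\circ d$ vanishes on the other basis elements of $L_2$. So $\theta\circ d$ takes values in the integer constants. It follows that
\[
\widetilde M=\bigl(C(X_0,\T)\oplus L_0\bigr)\big/\{(\theta(l)\bmod\Z,\,-dl):l\in L_1\}
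\]
is an extension of $M$ by $C(X_0,\T)$. Let $(X_1,\Gamma_1)$ be the corresponding torus extension. Since $X_0$ is acyclic, $H^k(X_1)=\ext kM$.

By Lemmas \ref{lem:leray} and \ref{lem:wedge}, we may compute homology using $\Gamma_0$, and $\tau_{\geq2}\CC(X_1)$ is negligible. Hence the map
\begin{equation}\label{eq:trunc}
H_n(\Gamma_0;\CD(X_1))\to H_n(X_1,\Gamma_1)
\end{equation}
is bijective for $n\geq0$, and is injective with free cokernel for $n=-1$.

Let $\CP$ be the complex
\[
L_2\xrightarrow{\ (-\theta d,\ d)\ }\Z\oplus L_1\xrightarrow{\ (0,\ d)\ }L_0,
\]
in homological degrees $1$, $0$ and $-1$. Map it to $\CD(X_1)$ by $(n,l)\mapsto n+\theta(l)$ in degree $0$, and by $L_0\to\widetilde M\subseteq C(X_1,\T)$ in degree $-1$. This is a chain map. It is a quasi-isomorphism, since it induces the identity on the only nonzero homology groups, which are $\Z$ in degree $0$ and $M$ in degree $-1$. The $L_i$ are free and $\Gamma_0$ is acyclic, so $H_*(\Gamma_0;\CP)$ is the homology of $\Z\otimes_{\Gamma_0}\CP$.

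By the last paragraph of Construction \ref{con:module} and by \eqref{eq:theta}, the complex $\Z\otimes_{\Gamma_0}\CP$ is the direct sum of three complexes. One is contractible. One is the group $\Z\otimes_{\Gamma_0}M'$, in degree $-1$. The third is
\[
R\xrightarrow{\ -(\epsilon,\partial)\ }\Z\oplus F,
\]
in degrees $1$ and $0$, where $r$ corresponds to $p\otimes p_{r,\varnothing}$ and $e\in F$ corresponds to $p\otimes e$. Parts (i) and (ii) now follow from \eqref{eq:pres} and \eqref{eq:trunc}.

For (iii), let $u_e\in\widetilde M$ be the image of $w\otimes e$. By \eqref{eq:root}, $d(p\otimes e)=(t-1)(w\otimes e)$. So $(p\otimes e,\,w\otimes e)$ is a cycle in the cone of $t-1$ on $\CP$. It maps to $p\otimes e$ in $\Z\otimes_{\Gamma_0}\CP$, and to $(\chi(e),u_e)$ in the cone of $t-1$ on $\CD(X_1)$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm:system}
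There is a good system $(X,\Gamma)$ extending $(X_1,\Gamma_1)$ with the following properties.
\begin{enumerate}
\item $\dim X=1$.
\item $H_n(X,\Gamma)=0$ for $n\geq1$, the map $H_0(X_1,\Gamma_1)\to H_0(X,\Gamma)$ is bijective, and $H_{-1}(X,\Gamma)\cong G_1$.
\item In the finite case, $\Gamma$ is elementary amenable and $M_\Gamma(X)\to M_{\Gamma_0}(X_0)$ is an affine homeomorphism.
\item In the infinite case, $X\prec O$ for every nonempty open $O\subseteq X$.
\end{enumerate}
The group $\Gamma$ is acyclic, and it depends only on whether we are in the finite or the infinite case.
\end{thm}

\begin{proof}
We construct successive good extensions $(X_n,\Gamma_n)$, with $H^1(X_n)$ free abelian, together with surjections $\kappa_n\colon H_{-1}(X_n,\Gamma_n)\to G_1$ that have free kernel. Proposition \ref{prop:first}(i) provides $\kappa_1$. The passage from $n$ to $n+1$ has three steps.

\emph{Step 1.} In the infinite case only, replace $(X_n,\Gamma_n)$ by $(X_n\times Y,\Gamma_n\times\Omega)$. This system is good. Since $(Y,\Omega)$ is acyclic, neither $H^1$ nor the homology groups change. Let $O\subseteq X_n$ be open and nonempty. By minimality, $X_n=\bigcup_{i\leq k}\gamma_i^{-1}O$ for some $\gamma_1,\dots,\gamma_k\in\Gamma_n$. Take $U_1,\dots,U_k$ as in Proposition \ref{prop:paradox}(i). Moving $\gamma_i^{-1}O\times Y$ piecewise into $O\times U_i$, we get
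\begin{equation}\label{eq:prec}
X_n\times Y\prec O\times Y.
\end{equation}

\emph{Step 2.} Apply Proposition \ref{prop:flat}. The space becomes one-dimensional, $H^1$ remains free, and $H_{-1}$ acquires a free direct summand. Extend $\kappa_n$ by zero on this summand. The kernel $J$ of the extended map is free.

\emph{Step 3.} Apply Proposition \ref{prop:kill} to $J$, and call the result $(X_{n+1},\Gamma_{n+1})$. Then $H_{-1}(X_{n+1},\Gamma_{n+1})$ is the direct sum of $G_1$ and a free abelian group. Let $\kappa_{n+1}$ be the projection onto $G_1$.

Let $(X,\Gamma)$ be the limit. It is good by Lemma \ref{lem:regular}. The space $X$ is an infinite continuum and is the inverse limit of the one-dimensional spaces produced in Step 2. This gives (i). No step changes the homology in degrees $\geq0$. The map $H_{-1}(X_n,\Gamma_n)\to H_{-1}(X_{n+1},\Gamma_{n+1})$ is $\kappa_n$ followed by a section of $\kappa_{n+1}$, so the colimit of these groups is $G_1$. This gives (ii).

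In the finite case, $\Gamma_0$ is elementary amenable, and we have used only regular extensions and limits. So (iii) follows from Lemma \ref{lem:regular}. Every nonempty open subset of $X$ contains the preimage of a nonempty open subset of some $X_n$, so (iv) follows from \eqref{eq:prec}.

Finally, $\Gamma_0$ depends only on the case, and at every step the new group depends only on the old one. Each step preserves acyclicity of the group.
\end{proof}

\section{Almost elementary models for classifiable $C^*$-algebras}

It remains to pass from homology to $K$-theory. For $\mu\in M_\Gamma(X)$, let $\hat\mu$ be the trace on $C(X)\rtimes_r\Gamma$ obtained by composing $\mu$ with the canonical conditional expectation.

\begin{prop}\label{prop:K}
Let $(X,\Gamma)$ be a good system with $\dim X\leq1$ and $H_n(X,\Gamma)=0$ for $n\geq1$. Put $D=C(X)\rtimes_r\Gamma$. Then $K_1(D)\cong H_{-1}(X,\Gamma)$, and there is an isomorphism $\Phi\colon H_0(X,\Gamma)\to K_0(D)$ with $\Phi[1]=[1_D]$. Moreover, there is a sign $\varsigma\in\{\pm1\}$ such that
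\begin{equation}\label{eq:rot}
\hat\mu\bigl(\Phi[t,u,\varphi]\bigr)\equiv\varsigma\int\varphi\,d\mu\pmod\Z
\end{equation}
for all classes $[t,u,\varphi]$ and all $\mu\in M_\Gamma(X)$.
\end{prop}

\begin{proof}
For a spectrum $E$, let $E(X)$ be the spectrum of global sections of the constant sheaf $E$ on $X$. Its homotopy groups are the \v Cech $E$-cohomology groups of $X$. Then $KU(X)$ is the $K$-theory spectrum of $C(X)$, and the homotopy orbit spectrum $H\Z(X)_{h\Gamma}$ has homotopy groups $H_n(X,\Gamma)$.

The action is amenable, so the Baum--Connes conjecture holds for $\Gamma$ with coefficients in $C(X)$ \cite{Tu,CEO}. We use the homotopy-theoretic form of the assembly map \cite{Kr}. As $\Gamma$ is torsion-free, the conjecture then says that the assembly map
\[
\pi_*\bigl(KU(X)_{h\Gamma}\bigr)\to K_*(D)
\]
is an isomorphism. This map is natural with respect to inclusions of subgroups.

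Let $ku$ be connective $K$-theory, with Bott element $\beta$, and put $\mathbf L=ku(X)_{h\Gamma}$. Then $\mathbf L[\beta^{-1}]\simeq KU(X)_{h\Gamma}$. The cofibre sequence $\Sigma^2ku\to ku\to H\Z$ gives exact sequences
\[
H_{n+1}(X,\Gamma)\to\pi_{n-2}\mathbf L\xrightarrow{\ \beta\ }\pi_n\mathbf L\to H_n(X,\Gamma)\to\pi_{n-3}\mathbf L .
\]
Since $X$ is an inverse limit of finite graphs, $\pi_n(ku(X))=0$ for $n\leq-2$. The same is therefore true of $\mathbf L$. Hence $\pi_n\mathbf L\cong H_n(X,\Gamma)$ for $n=0$ and $n=-1$. By hypothesis, $\beta\colon\pi_{n-2}\mathbf L\to\pi_n\mathbf L$ is bijective for $n\geq1$. Hence $\pi_n\mathbf L\cong K_n(D)$ for $n\geq-1$. This gives both isomorphisms, and $\Phi$ preserves the unit by naturality for the trivial subgroup.

The identification $\pi_0\mathbf L\cong H_0$ used only the dimension of $X$, so it is also valid for the subgroup $\langle t\rangle$. Thus $\Phi[t,u,\varphi]$ is the image of a class $x\in K_0(C(X)\rtimes\langle t\rangle)$. For an infinite cyclic group, the long exact sequence of homotopy orbits is the Pimsner--Voiculescu sequence. So the boundary of $x$ in $K^1(X)=H^1(X)$ is $[u]$, up to a sign that depends only on conventions.

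Since $X$ is connected, $\mu$ is integer-valued on $K_0(C(X))$. In this situation, Exel's theorem \cite{Ex} says that the trace of a class in $K_0(C(X)\rtimes\langle t\rangle)$ is, modulo $\Z$, the rotation number of its boundary. As $tu-u=\varphi$ mod $\Z$, the rotation number of $[u]$ is $\int\varphi\,d\mu$ mod $\Z$, again up to a conventional sign. This proves \eqref{eq:rot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A unital classifiable $C^*$-algebra is stably finite if it has a trace and purely infinite otherwise. Let $\Gamma_{\mathrm f}$ and $\Gamma_{\mathrm p}$ be the groups of Theorem \ref{thm:system} in the finite and the infinite case. Given $A$, let $(X,\Gamma)$ be the system of that theorem, and put $D=C(X)\rtimes_r\Gamma$.

By Theorem \ref{thm:known}(ii) and (iii), the action is almost finite in the finite case and purely infinite in the infinite case. In both cases it is almost elementary, and $D$ is classifiable by Theorem \ref{thm:known}(i). Since the action is free, $\mu\mapsto\hat\mu$ identifies $M_\Gamma(X)$ with $T(D)$. Proposition \ref{prop:first}, Theorem \ref{thm:system} and Proposition \ref{prop:K} give $K_1(D)\cong K_1(A)$, and an isomorphism $\Psi_0\colon K_0(A)\to K_0(D)$ with $\Psi_0[1_A]=[1_D]$.

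In the infinite case, $T(D)=\emptyset$, so $A\cong D$ by the Kirchberg--Phillips theorem \cite{Ph}.

In the finite case, Theorem \ref{thm:system}(iii) identifies $T(D)$ with $T(A)$. For $x\in K_0(A)$ put
\[
\delta(x)=\rho_D(\Psi_0x)-\varsigma\rho_A(x)\in\Aff T(A).
\]
If $x=e\in F$, this function is integer-valued by Lemma \ref{lem:chi}, Proposition \ref{prop:first}(iii) and \eqref{eq:rot}. Also $\delta[1_A]=1-\varsigma$. These elements generate $K_0(A)$, and $T(A)$ is connected, so $\delta$ is a homomorphism into the integer constants. Define
\[
\Psi(x)=\varsigma\bigl(\Psi_0(x)-\delta(x)[1_D]\bigr).
\]
Then $\rho_D\circ\Psi=\rho_A$ and $\Psi[1_A]=[1_D]$. The map $\Psi$ is bijective on the infinite cyclic subgroups generated by the units, and it agrees with $\varsigma\Psi_0$ on the quotients by these subgroups. So it is an isomorphism. Thus $A$ and $D$ have isomorphic invariants \eqref{eq:inv}, and $A\cong D$ by the classification theorem \cite{CGSTW}.
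\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:char} and \ref{cor:diag}]
In Corollary \ref{cor:char}, (i) implies (iii) by Theorem \ref{thm:main}, and (iii) implies (ii) by passing to the transformation groupoid. Under (ii) the unit space is infinite, since otherwise $A$ would be a matrix algebra. So (ii) implies (i) by Theorem \ref{thm:known}(i). For Corollary \ref{cor:diag}, the transformation groupoid of a free action is principal. Hence, for the action of Theorem \ref{thm:main}, $C(X)$ is a $C^*$-diagonal in $C(X)\rtimes_r\Gamma$ with trivial twist.
\end{proof}

\end{document}
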